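\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\L}{{\mathbb L}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Sch}{{\mathbf{Sch}}}
\newcommand{\cn}{{\tilde c_1}}
\newcommand{\Oa}{\Omega^{\mathrm a}}
\newcommand{\Om}{\Omega^{\mathrm m}}


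\begin{document}

\title{Double point cobordism over fields and over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Levine and Pandharipande proved that algebraic cobordism over a field of characteristic 0 is presented by smooth varieties and double point degenerations. We prove the same over every field. With regular schemes in place of smooth ones, we also prove it over every discrete valuation ring and over $\Z$. The coefficients are integral, and neither the $abc$ conjecture nor resolution of singularities beyond dimension 2 is used. As a corollary, products of projective spaces form a rational basis for regular projective $\Z$-schemes modulo double point degenerations.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}
Levine and Morel \cite{LM} defined algebraic cobordism over an arbitrary field. Their cycles carry line bundles and have coefficients in the Lazard ring, and the formal group law is imposed as a relation. Levine and Pandharipande \cite[Theorem 1]{LP} showed that in characteristic 0 this apparatus can be replaced by one geometric relation, attached to double point degenerations.

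Their proof defines Chern classes by Bertini's theorem for base point free systems, and it pulls identities back from projective spaces by generic translation. Both steps fail in characteristic $p$ because of inseparability. Over $\Z$ there is a further obstacle: even for ample systems, the general Bertini theorem of Poonen \cite{Po} is conditional on the $abc$ conjecture.

We remove the hypothesis on the characteristic, and then extend the presentation to all separated schemes of finite type over $\Z$.

\subsection{Nonsingular schemes}
Let $R$ be a Noetherian ring of finite Krull dimension. Write $\Sch_R$ for the separated $R$-schemes of finite type. Two theories will be treated together.
\begin{enumerate}
\item[$\bullet$] In the {\em smooth theory}, {\em nonsingular} means smooth and quasi-projective over $R$, and $\dim Y$ is the largest dimension of a fiber.
\item[$\bullet$] In the {\em regular theory}, {\em nonsingular} means regular and quasi-projective over $R$, and $\dim Y$ is the Krull dimension.
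\end{enumerate}
Over a perfect field the two agree.

Divisors are effective, Cartier, and possibly empty. Divisors on a nonsingular scheme are {\em transverse} if their local equations form regular sequences and all their intersections are nonsingular. The bundle $\P(E)$ parametrizes rank one quotients of $E$. Evident pull-backs of bundles and push-forwards of classes are left out of the notation.

\subsection{Double point cobordism}
A {\em double point degeneration} is a morphism $\pi:Y\to\P^1_R$, with $Y$ nonsingular, for which $Y_\infty=\pi^{-1}(\infty)$ is a nonsingular divisor and
$$\pi^{-1}(0)=A+B$$
is a sum of two transverse divisors. Put
$$\P(\pi)=\P_{A\cap B}(\sO\oplus\sO(B)).$$

Let $X\in\Sch_R$. The group $\omega(X)$ is generated by the isomorphism classes $[Y]=[Y\to X]$ of projective morphisms with nonsingular source, additively in disjoint unions. The relations are
\begin{equation}\label{dp}
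[Y_\infty]=[A]+[B]-[\P(\pi)],
\end{equation}
one for each double point degeneration $\pi$ with $Y$ projective over $X$. Over a field, the smooth theory is the one defined in \cite{LP}.

\subsection{Algebraic cobordism}
Let $\L$ be the Lazard ring, with universal formal group law $F_\L(u,v)=\sum a_{ij}u^iv^j$. The $\L$-module $\Omega(X)$ is generated by cycles
$$[Y\to X;L_1,\dots,L_r],$$
where $Y\to X$ is as above and $L_\bullet$ is an unordered list of line bundles on $Y$. Cycles are additive in $Y$ and satisfy three relations.
\begin{enumerate}
\item[(Dim)] $[Y;L_\bullet]=0$ if there is a smooth morphism $Y\to Z$, with $Z$ nonsingular, by which more than $\dim Z$ of the $L_i$ are pulled back.
\item[(Sect)] $[Y;\sO(D),L_\bullet]=[D;L_\bullet]$ for a nonsingular divisor $D\subset Y$.
\item[(FGL)] $[Y;L\otimes M,L_\bullet]=F_\L(\cn(L),\cn(M))[Y;L_\bullet]$.
\end{enumerate}
Here $\cn(L)$ appends $L$ to the list. Over a field, the smooth theory is the algebraic cobordism of \cite[\S2.4]{LM}. In the other cases we have simply repeated that definition.

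In the smooth theory, and in the regular theory when $R$ is regular, both groups are graded. The degree of $[Y]$ is $N-\operatorname{codim}(Y,\P^N_R)$ for any embedding, and $\cn(L)$ has degree $-1$. We then write $\omega_*$ and $\Omega_*$.

\subsection{The comparison}
The rule $[Y]\mapsto[Y]$ defines a homomorphism
$$\vartheta:\omega(X)\to\Omega(X),$$
see Proposition \ref{map}. It respects the grading, projective push-forward, smooth pull-back and, in the smooth theory, external products.

\begin{thm}\label{one}
Let $k$ be any field. For every $X\in\Sch_k$, the map $\vartheta:\omega_*(X)\to\Omega_*(X)$ is an isomorphism.
\end{thm}

Finite and imperfect fields are allowed, $X$ may be singular, and the characteristic is not inverted. Theorem \ref{one} is contained in part (i) of the next result.

\begin{thm}\label{two}
Let $X\in\Sch_R$. The map $\vartheta$ is an isomorphism
\begin{enumerate}
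\item[(i)] in both theories, if $\Spec R$ has finitely many points,
\item[(ii)] in both theories, if $R$ is semilocal and $X$ is proper over $R$,
\item[(iii)] in the regular theory, if $R=\Z$.
\end{enumerate}
In the smooth theory over $\Z$, the map $\vartheta$ need not be surjective.
\end{thm}

Part (i) includes every discrete valuation ring. Part (iii) includes every separated scheme of finite type over the integers of a number field. We do not know whether the regular version holds over every excellent ring.

\subsection{Cobordism of arithmetic schemes}
The regular theory has the expected relation to $K$-theory and to Chow groups.

\begin{thm}\label{three}
Let $R$ be a field, a discrete valuation ring, or $\Z$. Let $X$ be regular and quasi-projective over $R$. In the regular theory,
\begin{enumerate}
\item[(i)] $\omega_*(X)\otimes_\L\Z\cong K_0(X)$, where $\L\to\Z$ classifies $u+v-uv$,
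\item[(ii)] $\omega_*(X)\otimes\Q\cong\CH_*(X)\otimes\L\otimes\Q$ as graded $\L$-modules.
\end{enumerate}
\end{thm}

We obtain the arithmetic form of \cite[Corollary 3]{LP}.

\begin{cor}\label{basis}
In the regular theory, the products $\P_\Z^{\lambda_1}\times\dots\times\P_\Z^{\lambda_r}$, indexed by all partitions $\lambda$, form a basis of $\omega_*(\Spec\Z)\otimes\Q$.
\end{cor}

Thus, whatever its bad fibers, a regular projective $\Z$-scheme has a nonzero multiple which is linked by double point degenerations over $\Z$ to a combination of products of projective spaces. The torsion of $\omega_*(\Spec\Z)$ is not determined here.

\subsection{Plan of the proof}
Sections \ref{sci} and \ref{sfgl} prove the comparison over any base where Bertini's theorem holds for {\em very ample} line bundles. The main step, Proposition \ref{key}, expresses an arbitrary nonsingular divisor by a universal series in very ample ones. That series turns out to be subtraction in the formal group law. No relation is pulled back by a morphism which is not smooth.

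Section \ref{sdes} shows that Bertini's theorem is needed only after suitable extensions of the base, of degree prime to any given prime. Over $\Z$ such extensions must ramify. They are constructed in Section \ref{sz} from polynomials with squarefree discriminant. Theorem \ref{three} is proven in Section \ref{sk}.

\subsection{Earlier work}
The closest result is \cite[Theorem 1]{LP}. The relations of Section \ref{srel}, the construction of $\vartheta$, and the use of towers of projective bundles come from there. Twisting a line bundle on the deformation to the normal cone is a device of \cite{LP,LeeP}.

Annala and Yokura \cite{AY} obtain a formal group law from double point relations among {\em derived} schemes, by solving the relation among three divisors. Proposition \ref{key} adapts their idea. The derived theory exists over very general bases and recovers $K$-theory \cite{An1}, but its cycles and degenerations may be singular, so transversality is not at issue. Over a perfect field, Annala \cite{An2} showed that smooth varieties generate it once the characteristic exponent is inverted. That result does not describe the relations among them. In characteristic 0 over a field, Theorem \ref{three} follows from \cite{LM,LP}, and the twisting argument for part (ii) is taken from \cite{LM}.

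For Bertini theorems over discrete valuation rings, including the use of extensions of controlled degree, see \cite{JS}. For arithmetic schemes see \cite{Au,Po,Wa}; extension of the ring of integers already appears in \cite{Au}. Our arithmetic inputs are the theorem of Bhargava, Shankar and Wang \cite{BSW} and Lipman's resolution of surfaces \cite{Li}.

Resolution of singularities in positive and mixed characteristic was announced in December 2026. For an account, and for consequences concerning the motivic spectrum MGL, see \cite{Bu,CD}. Nothing below depends on it.

\section{Double point relations}\label{srel}

\subsection{Blow-ups}
In both theories, a smooth quasi-projective scheme over a nonsingular scheme is nonsingular, and a nonempty nonsingular divisor has smaller dimension than the ambient scheme. A closed immersion $Z\subset Y$ of nonsingular schemes is a regular embedding, and $\Bl_ZY$ is nonsingular.

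Let $Z$ have positive codimension and conormal bundle $\eta$. The deformation to the normal cone, $\Bl_{Z\times0}(Y\times\P^1)$, is a double point degeneration. Its relation in $\omega(Y)$ reads
\begin{equation}\label{bl}
[\Bl_ZY]=[Y]-[\P(\eta\oplus\sO)]+[\P_{\P(\eta)}(\sO\oplus\sO(1))].
\end{equation}

\begin{lem}\label{abc}
Let $A,B,C\subset Y$ be transverse divisors with $C\sim A+B$, and let $E=A\cap B\cap C$. In $\omega(Y)$,
$$[C]=[A]+[\Bl_EB]-[\P_{A\cap B}(\sO\oplus\sO(B))].$$
In particular, transverse linearly equivalent divisors have the same class.
\end{lem}

\begin{proof}
Blow up $A\cap C$. The proper transforms $A_1\cong A$ and $C_1\cong C$ are disjoint. The total transform of $B$ is $B_1=\Bl_EB$, which meets $A_1$ and $C_1$ in copies of $A\cap B$ and $B\cap C$. We still have $C_1\sim A_1+B_1$.

Now blow up $B_1\cap C_1$, which misses $A_1$. The proper transforms of $A_1+B_1$ and $C_1$ are isomorphic to these schemes. They are disjoint and linearly equivalent, so they are the fibers over $0$ and $\infty$ of a morphism to $\P^1$. The formula is relation \eqref{dp} for this morphism. The last claim is the case $B=\emptyset$.
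\end{proof}

\subsection{The map $\vartheta$}
\begin{prop}\label{map}
The map $\vartheta$ is well defined, and its image is an $\L$-submodule of $\Omega(X)$.
\end{prop}

\begin{proof}
Write $F_\L=u+v+uvF^{11}(u,v)$. Given a double point degeneration, let $N$ be the normal bundle of $D=A\cap B$ in $A$. Its normal bundle in $B$ is $N^{-1}$. By (Sect) and (FGL),
$$[Y_\infty]=[A]+[B]+\epsilon,\qquad \epsilon=F^{11}(\cn(N^{-1}),\cn(N))[D].$$
The deformation to the normal cone of $D\subset A$ has the same $D$ and $N$. For it, the identity pushes forward to $[A]=[A]+[\P(\pi)]+\epsilon$ in $\Omega(A)$. Hence \eqref{dp} holds in $\Omega(X)$.

For $n,m\ge1$, the hypersurface $H_{n,m}\subset\P^n\times\P^m$ with equation $\sum_{i\le\min(n,m)}x_iy_i=0$ is smooth over $R$. By (Sect) and (FGL),
$$[Y\times H_{n,m}]=\sum_{i\le n,\ j\le m}a_{ij}\,[Y\times\P^{n-i}\times\P^{m-j}].$$
By induction on $n+m$, multiplication by $a_{nm}$ preserves the image of $\vartheta$. The $a_{nm}$ generate $\L$.
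\end{proof}

\section{Complete intersections}\label{sci}

\subsection{The Bertini hypothesis}
A line bundle is {\em very ample} if it is the pull-back of $\sO(1)$ by an immersion into some $\P^N_R$. In Sections \ref{sci} and \ref{sfgl} we assume:
\begin{enumerate}
\item[(B)] Given a nonsingular $Y$, a very ample $L$ on $Y$, and finitely many nonsingular closed subschemes $Z\subset Y$, some section of $L$ cuts a nonsingular divisor on every $Z$.
\end{enumerate}
Apply (B) to $Y$ and to the intersections in finitely many transverse families. We see that all these families can be extended by one and the same member of $|L|$.

\subsection{Integrals}
A smooth projective $R$-scheme $T$ acts on every group $\omega(X)$ by $[Y]\mapsto[Y\times T]$. Let $\Lambda$ be the commutative ring generated by these operators. They commute with push-forward. So an element of $\Lambda$ is zero exactly when it kills $[Y]\in\omega(Y)$ for every nonsingular $Y$.

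Let $Y$ be nonsingular. Take a variable $u_L$ for each isomorphism class of very ample line bundles on $Y$. Let $\Lambda_Y$ be the ring of power series over $\Lambda$ which involve finitely many of these variables. Put
$$\int_Yu_{L_1}\cdots u_{L_r}=[H_1\cap\dots\cap H_r]\in\omega(Y)$$
for transverse divisors $H_i\in|L_i|$.

The choice of divisors does not matter. Given two choices $H_\bullet$ and $H'_\bullet$, hypothesis (B) provides a third, $H''_\bullet$, whose union with either is transverse. We may replace $H_i$ by $H''_i$, one index at a time, by applying Lemma \ref{abc} on the intersection of the other $r-1$ divisors. The same holds for $H'_\bullet$.

Monomials of degree greater than $\dim Y$ integrate to zero. Hence $\int_Y$ extends to a $\Lambda$-linear map $\Lambda_Y\to\omega(Y)$. For a nonsingular closed subscheme $Z\subset Y$, we define $\int_ZP$ by restricting the line bundles. If $H\in|L|$ is nonsingular, then $\int_Yu_LP=\int_HP$.

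Write $P\equiv P'$ if $\int_YPQ=\int_YP'Q$ for all $Q\in\Lambda_Y$. This is congruence modulo an ideal which contains every series of order greater than $\dim Y$. It is therefore preserved when elements without constant term are substituted into a power series.

\subsection{Towers}
A {\em tower type} $T$ in the letters $L_1,\dots,L_s$ is a finite list of instructions. Each instruction forms a bundle $\P(\bigoplus M_j)$ over the preceding stage. The $M_j$ are prescribed monomials, with integer exponents, in the letters and the tautological bundles of the earlier stages. Given line bundles $L_1,\dots,L_s$ on $Y$, we obtain a smooth projective morphism $T(Y)\to Y$, compatible with base change.

\begin{lem}\label{tower}
For each type $T$ there is a series $t_T\in\Lambda[[x_1,\dots,x_s]]$ such that
$$[T(Y)]=\int_Yt_T(u_{L_1},\dots,u_{L_s})$$
for all nonsingular $Y$ and all very ample $L_1,\dots,L_s$.
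\end{lem}

\begin{proof}
Let $T^{(i)}$ be the type obtained by replacing the first $i$ letters by $\sO$. Then $T^{(0)}=T$, and $T^{(s)}(Y)=Y\times T_0$ for a fixed smooth projective $T_0$.

Choose a nonsingular $H_i\in|L_i|$, and let $W=\Bl_{H_i\times0}(Y\times\P^1)$. The fiber of $W$ over 0 is $Y+\mathsf E$, where $\mathsf E=\P_{H_i}(L_i^{-1}\oplus\sO)$. The line bundle $L_i(-\mathsf E)$ restricts to $L_i$ on $W_\infty$, to $\sO$ on the component $Y$, and to $L_i\otimes\sO_{\mathsf E}(1)$ on $\mathsf E$.

Build the tower $T^{(i-1)}$ over $W$ with $L_i(-\mathsf E)$ in place of $L_i$. It is smooth over $W$, so it is a double point degeneration. Its relation is
$$[T^{(i-1)}(Y)]=[T^{(i)}(Y)]+[T'_i(H_i)]-[T''_i(H_i)].$$
Here $T'_i(H_i)$ is the part of the tower over $\mathsf E$, and $T''_i(H_i)=T^{(i)}(H_i)\times_{H_i}\mathsf E$. Both are towers over $H_i$ in the letters $L_1,\dots,L_s$, of types which depend only on $T$ and $i$.

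The recursion
$$t_T=[T_0]+\sum_{i=1}^sx_i\,(t_{T'_i}-t_{T''_i})$$
defines the series for all types at once, degree by degree. Sum the relations over $i$ and use induction on $\dim Y$.
\end{proof}

\subsection{Arbitrary divisors}
\begin{prop}\label{key}
There is a series $g\in\Lambda[[w,v]]$ with constant term $1$ for which
$$G(w,v)=\frac{w-v}{g(w,v)}$$
has the following property. If $D\subset Y$ is any nonsingular divisor, and if $M$ and $L=M(D)$ are very ample, then for all $P\in\Lambda_Y$,
$$\int_DP=\int_YG(u_L,u_M)\,P.$$
\end{prop}

\begin{proof}
Choose $B\in|M|$ and $C\in|L|$ with $D,B,C$ transverse. The conormal bundle of $E=D\cap B\cap C$ in $B$ is $(M\otimes L^{-1})\oplus L^{-1}$. Lemma \ref{abc} and \eqref{bl} give
$$[C]-[B]=[D]-[T_1(D\cap B)]-[T_2(E)]+[T_3(E)]$$
for three fixed types in the letters $L,M$. Put
$$g=1-v\,t_{T_1}-vw\,(t_{T_2}-t_{T_3}).$$
By Lemma \ref{tower}, the identity
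$$\int_Y(u_L-u_M)\,Q=\int_Dg(u_L,u_M)\,Q$$
holds for $Q=1$. Replacing $Y$ by a complete intersection transverse to $D$ gives it for every monomial $Q$, and hence for every $Q$. Take $Q=P/g(u_L,u_M)$.
\end{proof}

Write $c(D)=G(u_{M(D)},u_M)$. By Proposition \ref{key}, its class modulo $\equiv$ is independent of $M$. It therefore depends only on $\sO(D)$, and $c(D)\equiv u_{\sO(D)}$ when $\sO(D)$ is very ample. Repeated use of the Proposition gives
\begin{equation}\label{prod}
\int_Yc(D_1)\cdots c(D_r)\,P=\int_{D_1\cap\dots\cap D_r}P
\end{equation}
for transverse divisors $D_1,\dots,D_r$.

\section{The formal group law}\label{sfgl}

\subsection{Construction}
The linear term of $G$ is $w-v$. So there is a unique series $F\in\Lambda[[u,v]]$ without constant term satisfying
$$G(F(u,v),v)=u,\qquad F(G(w,v),v)=w.$$
Its linear term is $u+v$, and $F(0,v)=v$ since $G(v,v)=0$. Whenever $D$ is a nonsingular divisor and $M$, $M(D)$ are very ample,
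\begin{equation}\label{add}
u_{M(D)}\equiv F(c(D),u_M).
\end{equation}
In particular, for very ample $L$ and $M$,
\begin{equation}\label{add2}
u_{L\otimes M}\equiv F(u_L,u_M).
\end{equation}

\subsection{Independence}
Very ample bundles suffice to detect power series.

\begin{lem}\label{ind}
Let $P\in\Lambda[[x_1,x_2,x_3]]$. If $\int_YP(u_{L_1},u_{L_2},u_{L_3})=0$ for all nonsingular $Y$ and very ample $L_i$, then $P=0$.
\end{lem}

\begin{proof}
Write $P=\sum\lambda_Ix^I$. We prove $\lambda_I[Y]=0$ by induction on $\dim Y$ and, for fixed $Y$, by induction on $|I|$. Let
$$Y'=Y\times\P^I,\qquad \P^I=\P^{i_1}\times\P^{i_2}\times\P^{i_3}.$$
Choose a very ample $M$ on $Y$ and a nonsingular $H\in|M|$. In $\Lambda_{Y'}$, put $m=c(H\times\P^I)$. Let $h_j$ be the element attached in the same way to a coordinate hyperplane of $\P^{i_j}$.

Let $N=M\boxtimes\sO(1,1,1)$ and $n=u_N$. Computing $u_{N\otimes N}$ by \eqref{add2} and by \eqref{add} gives
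$$F(n,n)\equiv F(m,F(h_1,F(h_2,F(h_3,n)))).$$
The difference of the two sides has linear term $n-m-\sum h_j$. By the formal implicit function theorem, $n$ is congruent to a series in $m,h_1,h_2,h_3$ which begins with $m+\sum h_j$. By \eqref{add} again, for positive $b_1,b_2,b_3$, the variable of $M\boxtimes\sO(b_1,b_2,b_3)$ is congruent to such a series beginning with $m+\sum b_jh_j$.

By \eqref{prod}, the push-forward of $\int_{Y'}m^kh^J$ to $Y$ is $[\P^{I-J}]\int_Yu_M^k$ if $J\le I$, and is zero otherwise. For $k>0$ it is killed by every coefficient of $P$, by the first induction. For $k=0$ it is killed by the $\lambda_{I'}$ with $|I'|<|I|$, by the second.

Apply the hypothesis on $Y'$ to $L_i=M\boxtimes\sO(b_{i1},b_{i2},b_{i3})$, and push forward to $Y$. Only the terms with $k=0$, $J=I$ and $|I'|=|I|$ survive. Therefore
$$\Big(\text{coefficient of $h^I$ in }P\big(\textstyle\sum_jb_{1j}h_j,\sum_jb_{2j}h_j,\sum_jb_{3j}h_j\big)\Big)[Y]=0$$
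for all positive integers $b_{ij}$.

The left side is a polynomial in the $b_{ij}$ with coefficients in the group $\omega(Y)$. In each variable, some iterated finite difference vanishes identically. Running this recurrence backwards shows that the left side vanishes for all integers $b_{ij}$. The identity matrix gives $\lambda_I[Y]=0$.
\end{proof}

By \eqref{add2}, Lemma \ref{ind} applies to
$$F(x_1,x_2)-F(x_2,x_1)\quad\text{and}\quad F(F(x_1,x_2),x_3)-F(x_1,F(x_2,x_3)).$$
Hence $F$ is a commutative formal group law, and $G$ is its subtraction. Let $\varphi:\L\to\Lambda$ classify $F$.

\subsection{The inverse of $\vartheta$}
\begin{thm}\label{core}
If {\rm(B)} holds, then $\vartheta$ is an isomorphism for all $X$. If {\rm(B)} holds for $Y$ projective over $R$, then $\vartheta$ is an isomorphism for all proper $X$.
\end{thm}

\begin{proof}
The series in $\Lambda_Y$ without constant term, taken modulo $\equiv$, form an abelian group under $F$. Every line bundle is a quotient of very ample ones. So, by \eqref{add2}, the rule $L\mapsto u_L$ extends to a homomorphism $c$ from $\Pic(Y)$ to this group. Explicitly,
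$$c(L)=G(u_{L\otimes M},u_M)$$
for any $M$ with $M$ and $L\otimes M$ very ample. The formula is compatible with restriction to nonsingular closed subschemes, and $c(\sO(D))=c(D)$.

For $a\in\L$, put
$$\tau\big(a\,[Y\to X;L_1,\dots,L_r]\big)=\varphi(a)\int_Yc(L_1)\cdots c(L_r)\ \in\omega(X).$$
Relation (FGL) is respected because $c$ is a homomorphism. Relation (Sect) is Proposition \ref{key}.

For (Dim), let $\rho:Y\to Z$ be smooth. For any $M$ on $Z$, the element $c(\rho^*M)$ lies in the ideal generated by the $c(\rho^*K)$ with $K$ very ample on $Z$. Given very ample $K_1,\dots,K_s$ with $s>\dim Z$, choose transverse members on $Z$. Their inverse images are transverse and have empty intersection. So $\prod c(\rho^*K_i)\equiv0$ by \eqref{prod}, as required.

Thus $\tau:\Omega(X)\to\omega(X)$ is well defined, and $\tau\vartheta$ is the identity. By (FGL), every cycle is an $\L$-linear combination of cycles whose line bundles are very ample. By (B) and (Sect), those lie in the image of $\vartheta$. Proposition \ref{map} now shows that $\vartheta$ is surjective.

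If $X$ is proper, all schemes in the generators and relations are projective over $R$, once $Z$ is replaced in (Dim) by the image of $Y$. The constructions of Sections \ref{sci} and \ref{sfgl} preserve projectivity. We may then carry out the whole argument among projective schemes.
\end{proof}

\section{Descent}\label{sdes}

\subsection{Extensions of the base}
Consider a sequence of rings
$$R=R_0\subset R_1\subset R_2\subset\cdots,\qquad R_\infty=\bigcup R_n,$$
each finite and free over the preceding one. In the smooth theory we require the extensions to be \'etale. Let $d_n$ be the rank of $R_n$ over $R$. In this section and the next, a subscript $n$ or $\infty$ on a scheme denotes base change.

A finitely presented $R_\infty$-scheme is defined over some $R_n$. Call it nonsingular if its model is nonsingular over $R_m$ for all large $m$. Define transversality and dimension in the same way. Every construction above can be made at a finite level and commutes with the flat extensions $R_n\subset R_m$. So the definitions of $\omega$ and $\Omega$, and Sections \ref{srel}--\ref{sfgl}, apply over $R_\infty$.

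An identity in $\omega(X_\infty)$ or $\Omega(X_\infty)$ follows from finitely many relations, so it holds over $R_n$ for large $n$. A nonsingular $R_n$-scheme is nonsingular over $R$, of the same dimension. The identity may therefore be pushed forward to $X$.

The sequence is {\em adapted} to a nonsingular $R$-scheme $Y$ if, for all $n$, the scheme $Y_n$ is nonsingular and
$$[Y_n]=d_n[Y]\in\omega(Y).$$

\begin{prop}\label{descent}
Suppose that for each prime $\ell$ and each finite set $\sY$ of nonsingular $R$-schemes there is a sequence, adapted to all members of $\sY$, for which every $d_n$ is prime to $\ell$ and $R_\infty$ satisfies {\rm(B)}. Then $\vartheta$ is an isomorphism for all $X\in\Sch_R$. For proper $X$, it suffices to have {\rm(B)} for projective schemes.
\end{prop}

\begin{proof}
Let $\vartheta(\xi)=0$. Write a representative of $\xi$ as a combination of defining relations of $\Omega(X)$, and let $\sY$ contain all schemes which occur. The relations survive base change, so $\xi_\infty$ vanishes in $\Omega(X_\infty)$. By Theorem \ref{core}, it vanishes in $\omega(X_\infty)$. Passing to a finite level and pushing forward gives $d_n\xi=0$.

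Next consider a generator $[Y;L_\bullet]$, and take $\sY=\{Y\}$. By Theorem \ref{core} over $R_\infty$, the class $[Y_n;L_\bullet]$ lies in the image of $\vartheta$ for large $n$. Applying the operators $\cn(L_i)$ to the identity $[Y_n]=d_n[Y]$ in $\Omega(Y)$ shows that this class is $d_n[Y;L_\bullet]$.

Together with Proposition \ref{map}, we find that each element of the kernel or cokernel is killed by an integer prime to $\ell$. Since $\ell$ is arbitrary, both groups vanish.
\end{proof}

\subsection{Critical hyperplanes}
Let $Z$ be a finite disjoint union of subschemes of $\P^N_R$. For $a=(a_0,\dots,a_N)$, put $h_a=\sum a_ix_i$. A geometric point $(z,a)$ of $Z\times_R\A^{N+1}$ is {\em critical} if $h_a$ vanishes to second order at $z$ on the geometric fiber of $Z$. Equivalently, a local equation $h_a$ and its differential in $\Omega^1_{Z/R}\otimes k(z)$ both vanish. The critical points form a constructible set. Let
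$$\Delta\subset\A^{N+1}_R$$
be its image, which is also constructible.

\begin{lem}\label{jets}
{\rm(i)} Every fiber $\Delta_s$ lies in a hypersurface.

{\rm(ii)} Let $S$ be a finite $R$-algebra over which $Z_S$ is nonsingular, and let $a\in S^{N+1}$. Then $h_a$ defines a nonsingular divisor at each of its zeros $z\in Z_S$ for which $(z,a)$ is not critical.
\end{lem}

\begin{proof}
At a closed point $z$ of a geometric fiber $Z_s$, the linear forms surject onto $\sO_{Z_s,z}/\fm_z^2$. This space has dimension at least $1+\dim_zZ_s$. So the critical set over $s$ has dimension at most $N$, which proves (i).

In (ii), the relative differential of $h_a$ is nonzero at $z$. In the smooth theory, apply the Jacobian criterion. In the regular theory, observe that $h_a\notin\fm_z^2\subset\sO_{Z_S,z}$.
\end{proof}

\subsection{Proof of Theorem \ref{one} and of Theorem \ref{two}(i),(ii)}
Let $R$ be semilocal. For $e\ge1$, choose a monic $\phi_e\in R[t]$ of degree $e$ as follows. Modulo a maximal ideal with finite residue field, $\phi_e$ is irreducible. Modulo any other maximal ideal, it is a product of distinct linear factors, none of which divides $\phi_{e-1}$.

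Then $S_e=R[t]/(\phi_e)$ is finite \'etale over $R$. For $e\ge2$, the function $\phi_e/\phi_{e-1}$ is a morphism $\P^1_R\to\P^1_R$. Its fibers over $0$ and $\infty$ are $\Spec S_e$ and $\Spec S_{e-1}\sqcup\Spec R$. Taking the product with $Y$ and using induction, we obtain
$$[Y\otimes S_e]=e[Y]$$
for every nonsingular $Y$. Let $e_1<e_2<\cdots$ be prime to $\ell$. The sequence $R_n=S_{e_1}\otimes\dots\otimes S_{e_n}$ is then adapted to every $Y$.

We check (B) over $R_\infty$. The data give a disjoint union $Z$ of subschemes of $\P^N_{R_n}$ for some $n$; in case (ii) they are closed. Let $\Theta$ be the finite set of all points of $\Spec R_n$ in case (i), and of its closed points in case (ii). For $s\in\Theta$, let $\delta_s$ be a nonzero polynomial vanishing on $\Delta_s$.

For every maximal ideal $\fm\subset R$, the ring $S_e/\fm S_e$ contains a field with at least $2^e$ elements. By the Chinese remainder theorem, $S_e$ contains a set $U$ of $2^e$ elements whose pairwise differences are units. The scheme $\Spec(R_n\otimes S_e)$ has at most $e$ points over $s$. At each of them, $\delta_s$ vanishes on at most $\deg(\delta_s)|U|^N$ elements of $U^{N+1}$. Choose $e=e_m$, with $m>n$, so that
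$$2^e>e\sum_{s\in\Theta}\deg\delta_s.$$
Then some $a\in U^{N+1}$ avoids $\Delta$ at all points over $\Theta$.

By Lemma \ref{jets}, over $R_m$ and all later rings, $h_a$ defines a nonsingular divisor at every point above $\Theta$. In case (i) these are all the points. In case (ii) every zero of $h_a$ specializes to such a point, which suffices. Proposition \ref{descent} completes the proof. \qed

\section{The integers}\label{sz}

Until Section \ref{e8} we work in the regular theory over $\Z$. The letter $\Sigma$ denotes a nonempty finite set of primes. A regular scheme of finite type over $\Z$ is smooth over $\Z[\Sigma^{-1}]$ for large $\Sigma$, since its generic fiber is smooth.

\subsection{A curve of hyperplanes}
We can no longer expect to avoid $\Delta$ at every prime. The next result shows that meeting it to first order is harmless.

\begin{lem}\label{sard}
Let $Z$ be a finite disjoint union of regular subschemes of $\P^N_\Z$. There are $\gamma\in\Z[t]^{N+1}$, a nonconstant $\Phi\in\Z[t]$ with simple roots, and a set $\Sigma$ outside which $Z$ is smooth, with the following properties.
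\begin{enumerate}
\item[(i)] The set $\gamma^{-1}(\Delta)$ is finite in each fiber of $\A^1_\Z$.
\item[(ii)] Let $S$ be the ring of integers of a number field, let $\theta\in S$, and let $\fp\subset S$ be a maximal ideal not above $\Sigma$. If $\Phi(\theta)\notin\fp^2$, then $h_{\gamma(\theta)}$ defines a regular divisor on $Z_S$ at all its zeros above $\fp$.
\end{enumerate}
\end{lem}

\begin{proof}
A hypersurface containing $\Delta_\Q$ spreads out to one containing almost all fibers of $\Delta$. So there is an integer $e\ge2$ such that every fiber of $\Delta$ lies in a hypersurface of degree less than $e$. For $c\in\Z^{N+1}$, put
$$\gamma(t)=(t+c_0,\ t^e+c_1,\ \dots,\ t^{e^N}+c_N).$$
Over any field, a nonzero polynomial of degree less than $e$ stays nonzero under this substitution, by uniqueness of expansions in base $e$. Hence (i) holds for all $c$.

Let $\sH\subset Z\times\A^1$ be the zero scheme of $h=h_{\gamma(t)}$. If $c$ is regarded as a variable, the zero scheme is a bundle of affine hyperplanes over $Z\times\A^1$. By generic smoothness in characteristic 0, we may fix $c$ so that $\sH_\Q$ is a smooth divisor. Let $\Gamma\subset\sH$ be the set where $(z,\gamma(t))$ is critical. By (i), we may choose $\Phi$ so that $\Phi(t)$ vanishes on $\Gamma_\Q$.

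At a point of $\Gamma_\Q$, the differential $dh$ is a nonzero multiple of $dt$. So $dt$ vanishes there as a form on $\sH_\Q$, and so does $d\Phi(t)$. Write $\Gamma_\Q$ as a finite union of smooth subschemes, each closed in an affine open subset of $\sH_\Q$. Let $I$ be the ideal of one of them. Since $I/I^2$ injects into the restriction of $\Omega^1_{\sH_\Q}$, we have $\Phi(t)\in I^2$. For large $\Sigma$, these finitely many relations and the covering of $\Gamma$ extend over $\Z[\Sigma^{-1}]$, and $Z$ is smooth there. Thus
\begin{equation}\label{square}
\Phi(t)\in\fm_x^2\subset\sO_{\sH,x}\qquad\text{for all $x\in\Gamma$ not above $\Sigma$.}
\end{equation}

Let $y\in Z_S$ be a zero of $h_{\gamma(\theta)}$ above $\fp$. The scheme $Z_S$ is smooth over $S$ at $y$. If the image of $y$ in $\sH$ is not in $\Gamma$, Lemma \ref{jets} applies. Otherwise \eqref{square} gives
$$\Phi(\theta)\in\fm_y^2+(h_{\gamma(\theta)})\subset\sO_{Z_S,y}.$$
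Then $\Phi(\theta)$ lies in $\fp$, so it is a uniformizer at $\fp$. By smoothness, it is not in $\fm_y^2$. Hence $h_{\gamma(\theta)}\notin\fm_y^2$.
\end{proof}

\subsection{A sieve}
Order the monic integer polynomials
$$\phi=t^d+a_1t^{d-1}+\dots+a_d$$
by the height $\max|a_i|^{1/i}$. Let $\lambda_p$ be the density of those whose discriminant is not divisible by $p^2$. By \cite[Theorem 1.1]{BSW}, for every $d\ge1$, the polynomials with squarefree discriminant have density $\prod_p\lambda_p$, and this product is positive.

Call $\phi$ {\em $\Sigma$-good} if its discriminant is squarefree and it is irreducible modulo each $p\in\Sigma$. Then $\Z[t]/(\phi)$ is the ring of integers of a number field, unramified at $\Sigma$.

Let $\Phi\in\Z[t]$ have degree $n\ge1$ and simple roots. Suppose $\Sigma$ contains the primes dividing its discriminant and its leading coefficient $b$. Then
$$\sA=\Z[\Sigma^{-1}][t]/(\Phi)=\prod_j\sO_{K_j}[\Sigma^{-1}]$$
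for certain number fields $K_j$.

\begin{lem}\label{sieve}
{\rm(i)} For any $\Sigma$, there are $\Sigma$-good polynomials of every degree $d\ge1$.

{\rm(ii)} If $d\ge3n^2$, there is a $\Sigma$-good $\phi$ of degree $d$ which lies in the square of no maximal ideal $\fq\subset\sA$.
\end{lem}

\begin{proof}
We prove (ii). For (i), omit all conditions involving $\sA$.

The requirements at a prime $p$ are congruences modulo $p^2$. Let $\mu_p$ be their density. Every polynomial which is irreducible modulo $p$ satisfies them, since $d>n$. So $\mu_p>0$. For $\fq$ above $p\notin\Sigma$, the last $n$ coefficients of $\phi$ surject onto $\sA/\fq^2$. So $\mu_p\ge\lambda_p-np^{-2}$, and $\mu=\prod\mu_p$ is positive.

The polynomials which meet the requirements at all $p\le P$ have density at least $\mu$. It suffices to show that those among them which fail at some $p>P$ have upper density tending to 0 as $P\to\infty$. Failures of the discriminant condition contribute at most $\prod_{p\le P}\lambda_p-\prod_p\lambda_p$, by the theorem just quoted.

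For the conditions in $\sA$, bound the height by $T$ and fix $a_1,\dots,a_{d-n}$. The remaining coefficients range over a box with
$$V\asymp T^{dn-n(n-1)/2}$$
points, all of whose sides are at least $T^{d-n+1}\ge T^{2n^2}$. Implied constants will depend only on $\Phi$ and $d$.

If $P<p\le T^{n^2}$, every side is at least $p^2$. So $O(V/p^2)$ points of the box fail at $p$. These primes contribute $O(V/P)$.

For larger primes, embed the box in $\prod\sO_{K_j}$ by $\phi\mapsto b^d\phi\bmod\Phi$. All archimedean absolute values of the image are $O(T^d)$. At most $O(T^{d(n-1)})=o(V)$ points have a zero component. Distinct elements of an ideal $\mathfrak a\subset\sO_{K_j}$ differ by at least $(N\mathfrak a)^{1/[K_j:\Q]}$ in some absolute value. By packing, $\mathfrak a$ has $O(T^{d[K_j:\Q]}/N\mathfrak a)$ nonzero elements of size $O(T^d)$. Take $\mathfrak a=\fq^2$. The remaining failures number
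$$O\Big(\sum_{p>T^{n^2}}T^{dn}p^{-2}\Big)=O(T^{dn-n^2})=o(V).$$
Thus the conditions in $\sA$ contribute upper density $O(1/P)$.
\end{proof}

\subsection{Regular hyperplane sections}
\begin{prop}\label{bertini}
Let $Z$ be a finite disjoint union of regular subschemes of $\P^N_\Z$, and let $\Sigma$ be given. For every sufficiently large $d$, there is a $\Sigma$-good $\phi$ of degree $d$ such that, for $S=\Z[t]/(\phi)$, the scheme $Z_S$ is regular and some linear form over $S$ cuts a regular divisor on it.
\end{prop}

\begin{proof}
Take $\gamma$ and $\Phi$ from Lemma \ref{sard}, and enlarge $\Sigma$ so that Lemmas \ref{sard} and \ref{sieve} apply. Let $d\ge3(\deg\Phi)^2$ exceed the degrees of the finitely many points of $\gamma^{-1}(\Delta)$ above $\Sigma$. Take $\phi$ from Lemma \ref{sieve}(ii), and let $\theta\in S$ be the class of $t$.

Above $\Sigma$, the scheme $Z_S$ is \'etale over $Z$. Elsewhere it is smooth over $S$. So it is regular.

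It suffices to check the divisor of $h_{\gamma(\theta)}$ at closed points, and these lie above maximal ideals $\fp\subset S$. If $\fp$ is above $\Sigma$, then $\theta\bmod\fp$ has degree $d$. So $\gamma(\theta)$ avoids $\Delta$ at $\fp$, and Lemma \ref{jets} applies. For the other $\fp$, note that
$$S[\Sigma^{-1}]/(\Phi(\theta))=\sA/(\phi)$$
is a product of fields. Hence $\Phi(\theta)\notin\fp^2$, and Lemma \ref{sard} applies.
\end{proof}

\subsection{Degrees}
\begin{lem}\label{degree}
Let $\phi$ be $\Sigma$-good of degree $d$, and let $S=\Z[t]/(\phi)$. If $Y$ is regular, quasi-projective, and smooth over $\Z[\Sigma^{-1}]$, then $Y_S$ is regular and $[Y_S]=d[Y]$ in $\omega(Y)$.
\end{lem}

\begin{proof}
Let $W$ be regular of finite type, and smooth over $\Z$ at all points above $\Sigma$. Then $Y\times W$ is regular, because at each point it is smooth over one of the factors. In particular, $Y_S$ is regular.

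Choose $\Sigma$-good polynomials $\phi_e$ of each degree $e\le d$, with $\phi_d=\phi$. Put $S_e=\Z[t]/(\phi_e)$, and homogenize using $t=t_1/t_0$. For $e\ge2$, consider the integral surface $W'\subset\P^1_\Z\times\P^1_\Z$ defined by
$$s_0\,\phi_e(t_0,t_1)=s_1\,t_0\,\phi_{e-1}(t_0,t_1).$$
Its fibers over $s_1=0$ and $s_0=0$ are $\Spec S_e$ and $\Spec S_{e-1}\sqcup\Spec\Z$. These are regular Cartier divisors, so $W'$ is regular along them. The polynomials $\phi_e$ and $\phi_{e-1}$ are coprime modulo each $p\in\Sigma$. So $W'$ is isomorphic to $\P^1$ over a neighborhood of $\Sigma$.

By \cite{Li}, an excellent integral surface is resolved by finitely many normalizations and blow-ups of singular closed points. We obtain a projective morphism $W\to W'$, with $W$ regular, which is an isomorphism over the regular locus. Then $Y\times W$ is regular. The two fibers are flat over $\Z$, so their products with $Y$ are divisors, and these are regular too. Relation \eqref{dp} gives
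$$[Y_{S_e}]=[Y_{S_{e-1}}]+[Y].$$
Since $S_1=\Z$, the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{two}(iii)}
Fix $\ell$ and $\sY$ as in Proposition \ref{descent}. We construct rings $R_n$, together with finite sets $\sY_n$ of regular quasi-projective $R_n$-schemes, starting from $R_0=\Z$ and $\sY_0=\sY$.

Over each $R_m$ there are only countably many finite disjoint unions $Z$ of subschemes of a projective space. By diagonal enumeration, we may arrange that each such $Z$ is considered at some stage $n\ge m$.

If $Z_n$ is not regular, put $R_{n+1}=R_n$ and $\sY_{n+1}=\sY_n$. Otherwise choose $\Sigma$ so that all members of $\sY_n$ are smooth over $\Z[\Sigma^{-1}]$. Since $R_n$ is finite over $\Z$, the bundle $\sO(1)$ on $\P^N_{R_n}$ is very ample over $\Z$. Apply Proposition \ref{bertini} to $Z_n$, with $d$ prime to $\ell$, and put
$$R_{n+1}=R_n\otimes_\Z S.$$
A section of $\sO(1)$ cuts a regular divisor $H\subset Z_{n+1}$. Let $\sY_{n+1}$ consist of $H$ and the base changes of the members of $\sY_n$. These are regular by Lemma \ref{degree}.

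By the same Lemma, the sequence is adapted to $\sY$. If $Z$ becomes nonsingular over $R_\infty$, then every $Z_n$ is regular, by faithfully flat descent. So a divisor $H$ was constructed for $Z$, and it stays regular at all later stages. Thus $R_\infty$ satisfies (B), and Proposition \ref{descent} applies. \qed

\subsection{The smooth theory}\label{e8}
We prove the last assertion of Theorem \ref{two} with a well-known example. Let $Q\subset\P^7_\Z$ be the quadric of the $E_8$ lattice, with equation $\frac12\langle x,x\rangle=0$. It is smooth over $\Z$ because the lattice is even and unimodular. It has no real point.

In the smooth theory, $\omega_0(Q)$ is generated by finite \'etale $\Z$-schemes mapping to $Q$. By Minkowski's theorem these are unions of copies of $\Spec\Z$. So $\omega_0(Q)=0$.

Intersection numbers on the generic fiber define a homomorphism $\Omega_0(Q)\to\Z$, with $\L_{>0}$ acting by zero. It takes the value 2 on $\cn(\sO(1))^6[Q]$. Hence $\vartheta$ is not surjective. \qed

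\section{$K$-theory and Chow groups}\label{sk}

Let $R$ be a field, a discrete valuation ring, or $\Z$. We work in the regular theory and identify $\omega_*$ with $\Omega_*$. Let $\Oa$ and $\Om$ be the quotients $\Omega\otimes_\L\Z$ for the law $u+v-\beta uv$, with $\beta=0$ and $\beta=1$ respectively.

\subsection{Splitting}
\begin{lem}\label{split}
Let $E$ be a vector bundle on $X$. The $\L$-module $\Omega(X)$ is generated by cycles on which $E$ has a complete flag of subbundles.
\end{lem}

\begin{proof}
The submodules $\Omega^E$ generated by such cycles are preserved by push-forward, smooth pull-back and the operators $\cn$. We must show $[Y]\in\Omega^E(Y)$ for nonsingular $Y$.

First assume (B). We use induction on $\dim Y$, and then on the rank $r$. Twist $E$ so that $\sO(1)$ is very ample on $\P(E)$. By (B), some section $s$ of $E$ defines a regular divisor in $\P(E)$. Near a zero $y$ of $s$, this divisor has equation $\sum s_ix_i$. Its regularity at all $k(y)$-points of the fiber shows that $s_1,\dots,s_r$ are independent in $\fm_y/\fm_y^2$. So the zero scheme $Z$ of $s$ is regular of codimension $r$.

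On $\Bl_ZY$ the bundle $E$ has a line subbundle. So $[\Bl_ZY]\in\Omega^E$, by induction on the rank. By induction on the dimension, $\Omega^E$ contains $[Z]$, and hence the classes of towers over $Z$. Now apply \eqref{bl}.

In general, apply this argument over the rings $R_\infty$ constructed above. It gives $d_n[Y]\in\Omega^E(Y)$ with $d_n$ prime to any given prime, which suffices.
\end{proof}

The operators below commute with push-forward and with $\cn$. By repeated use of Lemma \ref{split}, identities among them may be checked on a class $[Y]\in\Omega(Y)$, with all bundles involved having complete flags.

\begin{lem}\label{pb}
Let $q:\P(E)\to Y$, where $E$ has rank $r\ge2$. Then $q_*q^*=\beta^{r-1}$ in $\Oa$ and $\Om$.
\end{lem}

\begin{proof}
An extension of $E''$ by $E'$ is the fiber over $\infty$ of an extension of $E''$ by $E'(1)$ on $Y\times\P^1$ which splits over 0. So we may assume $E=\bigoplus L_i$. We use induction on $r$, with the convention $\beta^0=1$. Put $y_i=\cn(L_i^{-1})$ and
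$$z=[\P(E)]-\beta^{r-1}[Y],\qquad z'=\beta^{r-2}[Y]-q_*\cn(\sO(1))[\P(E)].$$
The divisor $\P(E/L_i)$ has line bundle $L_i^{-1}(1)$, and it pushes forward to $\beta^{r-2}[Y]$. By (Sect) and (FGL),
$$y_iz=(1-\beta y_i)z'.$$
Comparing $i=1,2$ gives $(y_1-y_2)z=0$.

Apply this on $Y\times\P^N$ with $L_1$ replaced by $L_1\boxtimes\sO(-1)$. Let $\tilde z$ be the resulting class, and let $h$ be the hyperplane operator. We obtain
$$h\tilde z=(1-\beta y_1)^{-1}(y_2-y_1)\tilde z.$$
The class $\tilde z$ is a combination of schemes smooth over $Y$. So $h^N\tilde z=0$ for $N>\dim Y$, by (Dim). But $h^N\tilde z$ pushes forward to $z$.
\end{proof}

By Lemma \ref{pb} and \eqref{bl}, projective bundles over $Y$ and blow-ups of $Y$ along nonsingular centers all have class $[Y]$ in $\Om(Y)$.

\subsection{Proof of Theorem \ref{three}(i)}
On $\Om$, define operators
$$\langle L\rangle=1-\cn(L^{-1}),\qquad\langle E\rangle=q_*\langle\sO(1)\rangle q^*.$$
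The first is multiplicative in $L$. For a line subbundle $L\subset E$, the divisor $\P(E/L)$ has class $(1-\langle L(-1)\rangle)[\P(E)]$. Hence $\langle E/L\rangle=\langle E\rangle-\langle L\rangle$. By splitting, $\Om(X)$ is a $K_0(X)$-module satisfying the projection formula. For nonsingular $X$, put
$$\sigma:K_0(X)\to\Om(X),\qquad\sigma(\alpha)=\langle\alpha\rangle[X].$$

In the other direction, define
$$\chi[f:Y\to X;L_\bullet]=f_*\prod(1-[L_i^{-1}])\in K_0(X).$$
The three relations are respected; for (Dim), each factor raises the codimension of support on $Z$. Since $Rq_*\sO(1)=E$, the composition $\chi\sigma$ is the identity. It remains to prove
\begin{equation}\label{rr}
\sigma f_*=f_*\sigma
\end{equation}
for projective morphisms $f$ of nonsingular schemes, since then $[Y]=\sigma(f_*1)$ and $\sigma$ is surjective. It suffices to treat three cases.

\medskip\noindent{\bf Projective bundles.}
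The group $K_0(\P(E))$ is generated over $K_0(X)$ by the $\sO(-i)$ with $0\le i<r$. So we need $q_*\langle\sO(-i)\rangle q^*=0$ for $0<i<r$. Let $E$ have a flag $E_\bullet$ with quotients $L_j$. Lemma \ref{pb} for $\P(E/E_i)$ gives
$$q_*\prod_{j\le i}\big(1-\langle L_j(-1)\rangle\big)q^*=1.$$
Expand the product and use induction on $i$.

\medskip\noindent{\bf Divisors.}
Let $j:D\to X$ be a connected nonsingular divisor, and let $V\ne0$ be a vector bundle on $D$. Choose a locally free resolution
$$0\to E_1\to E_0\to j_*V\to0.$$
Locally the first map is diagonal, with entries equal to 1 or to an equation of $D$. This is an elementary transformation. The blow-up $W$ of $\P(E_0)$ along $\P(V)$ is also the blow-up of $\P(E_1)$ along $\P(\ker(E_0|_D\to V))$. If $\mathsf E$ is the first exceptional divisor, the tautological bundles satisfy $\sO_1(1)=\sO_0(1)(-\mathsf E)$.

Therefore $\sigma(E_0)-\sigma(E_1)$ is the push-forward of
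$$\langle\sO_0(1)\rangle\big(1-\langle\sO(-\mathsf E)\rangle\big)[W]=\langle\sO_0(1)\rangle[\mathsf E].$$
Since $\mathsf E$ is a projective bundle over $\P(V)$, the result is $j_*\sigma(V)$.

\medskip\noindent{\bf Closed immersions.}
Let $i:Z\to X$ have positive codimension. Let $\mu$ be the blow-up, with exceptional divisor $j:\mathsf E\to\Bl_ZX$ and projection $\rho:\mathsf E\to Z$. The key formula of \cite[Exp.~VII, \S3]{SGA} states that
$$\mu^*i_*\alpha=j_*\zeta,\qquad\zeta=\rho^*\alpha\cdot\sum_k(-1)^k[\Omega^k_{\mathsf E/Z}(k)].$$
Here $\rho_*\zeta=\alpha$, since $R\rho_*\Omega^k_{\mathsf E/Z}(k)=0$ for $k>0$. By the two preceding cases,
$$\sigma i_*\alpha=\mu_*\sigma\mu^*i_*\alpha=\mu_*j_*\sigma\zeta=i_*\rho_*\sigma\zeta=i_*\sigma\alpha.$$
This proves \eqref{rr}. \qed

\subsection{Proof of Theorem \ref{three}(ii)}
On $\Oa$, put $s(E)=\sum_kq_*\cn(\sO(1))^kq^*$. For a line subbundle $L\subset E$, relation (Sect) and Lemma \ref{pb} give
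$$(1-\cn(L))\,s(E)=s(E/L),$$
with $s(0)=1$. By splitting, the operators $s(E)^{-1}$ are commuting total Chern classes which satisfy the Whitney formula.

Let $\epsilon(x)=x+\cdots$ be a series over a $\Q$-algebra $C$. Make $C$ an $\L$-algebra by the law $\epsilon(\epsilon^{-1}u+\epsilon^{-1}v)$. Let $\td_\epsilon$ be the multiplicative class attached to $x/\epsilon(x)$, and let $T_Y$ be the virtual tangent bundle of $Y$ over $R$. The rule
$$[Y;L_\bullet]\mapsto\td_\epsilon(T_Y)\prod\epsilon(\cn(L_i))\,[Y]$$
defines an $\L$-linear map $\psi_\epsilon:\Omega(X)\to\Oa(X)\otimes C$. Indeed, (Dim) and (FGL) are clear, and (Sect) follows from $T_Y|_D=T_D+\sO(D)|_D$.

For $\epsilon=1-e^{-x}$, we obtain
$$\Om(X)\otimes\Q\xrightarrow{\ \psi_\epsilon\ }\Oa(X)\otimes\Q\longrightarrow\CH_*(X)\otimes\Q,$$
where the second arrow is the cycle map. The first arrow is surjective: it sends $[Y]$ to $[Y]$ plus terms of lower degree, and all degrees are at least $-1$. The composition is $\chi$ followed by the Riemann--Roch map. The latter commutes with projective push-forward and is a rational isomorphism over a regular base \cite[\S18.3, \S20.1]{Fu}. By part (i), the composition is an isomorphism. Hence so is the cycle map.

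Now let $\epsilon$ be the exponential of $F_\L$ over $\L\otimes\Q$. The graded map
\begin{equation}\label{iso}
\psi_\epsilon:\Omega_*(X)\otimes\Q\to\Oa(X)\otimes\L\otimes\Q\cong\CH_*(X)\otimes\L\otimes\Q
\end{equation}
is an isomorphism modulo $\L_{>0}$. Its target is free over $\L\otimes\Q$, and both sides are bounded below. By the graded Nakayama lemma, it is an isomorphism. \qed

\subsection{Proof of Corollary \ref{basis}}
We have $\CH_*(\Spec\Z)=\Z$. The map \eqref{iso} sends $[Y]$ to the genus of $Y_\Q$ attached to $x/\epsilon(x)$. This genus is multiplicative. By Lagrange inversion, its value on $\P^n$ is $n+1$ times the coefficient of $x^{n+1}$ in the logarithm of $F_\L$. Those coefficients are polynomial generators of $\L\otimes\Q$. \qed

\end{document}
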